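\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\cO{{\mathcal O}}
\def\rk{\operatorname{rk}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Pic{\operatorname{Pic}}
\def\ks{\operatorname{ks}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{The Hilbert series of a generic quadratic algebra,\\ up to one coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Anick conjectured that a generic algebra with $n$ generators and $r$ quadratic relations attains the Golod--Shafarevich bound, so that its Hilbert series is $(1-nt+rt^2)^{-1}$ truncated at the first non-positive coefficient. We prove, over any infinite field, that this formula gives every coefficient with at most one exception, provided that $r\geq n^2/4+40$, or that $r\geq\lfloor n^2/4\rfloor+2$ and $n$ is large. For $r=\lfloor n^2/4\rfloor+1$ and large $n$ there are at most five exceptions.

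We also show that in each degree the formula holds for all but at most three values of $r$. It follows that the Golod--Shafarevich bound on the number of relations of a $k$-step nilpotent algebra is sharp to within one relation, for all $n\geq4$ and all $k$, and that the conjecture holds in full for all but $O(\sqrt n)$ values of $r$. The algebras used in the proofs are defined by $r$ general points on the square of an elliptic curve.
\end{abstract}

\section{Introduction}

A basic problem about quadratic algebras, treated at length by Polishchuk and Positselski \cite[Chapter~6]{popo}, is to find the Hilbert series which occur for $n$ generators and $r$ relations. Complete lists exist in some small cases, such as the case $n=3$, $r=6$ settled by Iyudu and Shkarin \cite{two}. For general $n$ and $r$ even the smallest series, that of a generic algebra, is the subject of a conjecture. This paper is about that series.

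Let $\K$ be an infinite field. Denote by $h_k=h_k(n,r)$ the minimum of $\dim A_k$ over all $\K$-algebras $A$ given by $n$ generators of degree $1$ and $r\leq n^2$ homogeneous quadratic relations. The minimum is attained on a non-empty Zariski open set of $r$-tuples of relations, and it does not change when $\K$ is extended. Write
$$
\frac1{1-nt+rt^2}=\sum_{k\geq0}a_kt^k.
$$
Put $g_k=a_k$ if $a_0,\dots,a_k$ are all positive, and $g_k=0$ otherwise. The Golod--Shafarevich theorem \cite{gosh,popo} says that $h_k\geq g_k$.

\begin{conjecture}[Anick \cite{ani}]\label{conj}
$h_k(n,r)=g_k(n,r)$ for all $n$, $r$ and $k$.
\end{conjecture}

Anick proved this for $r\leq n^2/4$ and for $r\geq n^2/2$. From now on $n\geq4$ and $n^2/4<r\leq n^2$; in particular $r>n$. Set
$$
D=r-\frac{n^2}4,\qquad \theta=\arccos\frac n{2\sqrt r},\qquad \kappa=\frac\pi\theta,\qquad
\varphi_k=\frac1{4\cos^2\frac{\pi}{k+1}}\quad(k\geq2).
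$$
Then $a_k=r^{k/2}\sin((k+1)\theta)/\sin\theta$. So for $k\geq2$ the conditions $g_k=0$, $k+1\geq\kappa$ and $r\geq\varphi_kn^2$ are equivalent.

The closest earlier results are due to Iyudu and Shkarin. They proved the conjecture for $r\geq4(n^2+n)/9$ \cite{gs}, showed that $h_5=0$ for $r\geq n^2/3$ \cite{five}, and constructed finite dimensional algebras for $r>(n^2+n)/4$ \cite{semi}. For arbitrary $k$ they proved \cite{fib} that $h_k=0$ as soon as
\begin{equation}\label{old}
r\geq\varphi_kn^2+\tfrac12(1+\varphi_k)n+\tfrac14 .
\end{equation}
A more flexible problem, in which the relations may depend on their position in a word, is studied in the theory of frustration-free Hamiltonians \cite{como,hlsz}.

Our main result determines $h_k$ in all degrees except those very close to $\kappa-1$.

\begin{theorem}\label{main1}
Let $0<\varepsilon<1$. The equality $h_k=g_k$ holds for every $k$ with $|k+1-\kappa|\geq\Delta$, where one can take
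\begin{itemize}\itemsep=-2pt
\item[\rm(i)] $\Delta=\pi/\sqrt D$ if $D\geq10;$
\item[\rm(ii)] $\Delta=n^{-1+\varepsilon}$ if $r\geq\lfloor n^2/4\rfloor+2$ and $n\geq n_0(\varepsilon);$
\item[\rm(iii)] $\Delta=2+n^{-1+\varepsilon}$ if $r=\lfloor n^2/4\rfloor+1$ and $n\geq n_0(\varepsilon)$.
\end{itemize}
In particular, if $D\geq40$, or if $r\geq\lfloor n^2/4\rfloor+2$ and $n$ exceeds an absolute constant, then $h_k=g_k$ for all $k$ with at most one exception.
\end{theorem}

The theorem is uniform in $r$. It includes the range near $n^2/4$, where the number of non-zero coefficients is proportional to $n$. When $k$ is small, the next result is more precise.

\begin{theorem}\label{main2}
Let $k\geq2$. Then $h_k=g_k$ unless $\varphi_kn^2-2<r\leq\varphi_kn^2+1$.
\end{theorem}

Recall that $A$ is {\it $k$-step nilpotent} if $A_k=0$. It is conjectured in \cite{fib} that $\lceil\varphi_kn^2\rceil$ relations always suffice for this. Theorem~\ref{main2} replaces the error of order $n$ in (\ref{old}) by a single relation.

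\begin{corollary}\label{nil}
For all $n\geq4$ and $k\geq2$, the least number of quadratic relations defining a $k$-step nilpotent algebra on $n$ generators is $\lceil\varphi_kn^2\rceil$ or $\lceil\varphi_kn^2\rceil+1$.
\end{corollary}

\begin{corollary}\label{count}
For each $n$, Conjecture~$\ref{conj}$ holds in all degrees for all but $O(\sqrt n)$ values of $r$.
\end{corollary}

We do not prove Conjecture~\ref{conj} in full. What remains is essentially the coefficient in degree $k$ when $\kappa$ is very close to $k+1$.

The proof of (\ref{old}) in \cite{fib} divides the generators into groups whose ideal sizes are not integers, and the error comes from rounding them. We replace these sizes by slopes of vector bundles on an elliptic curve, which can be arbitrary rational numbers. We may and do assume that $\K$ is algebraically closed. Fix an elliptic curve $E$ over $\K$ and put $X=E\times E$. For a set $\Gamma\subset X$ of $r$ distinct points, $I_\Gamma$ is its ideal sheaf.

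Call a rational number $c>0$ {\it good} if there are such a set $\Gamma$ and stable bundles $F$, $G$ on $E$, of slopes $c$ and $r/c$, for which
\begin{equation}\label{van}
H^*(X,I_\Gamma\otimes(F\boxtimes G))=0.
\end{equation}
For these slopes the Euler characteristic $\deg F\deg G-r\rk F\rk G$ is zero, and so is $H^2$. Call an open interval $(p/q,p'/q')\subset(1,r)$ a {\it Farey interval} if $p,q,p',q'$ are positive integers with $p'q-pq'=1$. Call it {\it exceptional} if, in addition, $r$ divides $p$ or $p'$. Everything rests on the following statement.

\begin{lemma}\label{key}
A rational number $c\in[1,r]$ which lies in no exceptional interval is good.
\end{lemma}

The shape of this lemma is known in the theory of sheaves on complex abelian surfaces. Yoshioka \cite[Theorem~3.1]{yo} showed that a general stable sheaf whose Fourier--Mukai transform has two cohomology sheaves is built from two semihomogeneous pieces, with multiplicities as in Section~3 below; see also \cite{yy,cny}. We give a direct proof of the version we need, valid in every characteristic.

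Section~2 constructs the algebras and relates their Hilbert series to sequences of good numbers. Lemma~\ref{key} is proved in Section~3. In Section~4 we show that exceptional intervals are short and deduce the theorems and corollaries.

\section{Algebras defined by points of $E\times E$}

For a vector bundle $P$ on $E$, let $\mu(P)=\deg P/\rk P$. Let $\mu_{\max}(P)$ and $\mu_{\min}(P)$ be the extreme slopes in its Harder--Narasimhan filtration, with $\mu_{\max}(0)=-\infty$. If $Q\neq0$ is semistable, then the definition of semistability, Serre duality and the Riemann--Roch theorem give
\begin{equation}\label{slopes}
\begin{aligned}
\mu_{\max}(P)<-\mu(Q)&\ \Longrightarrow\ H^0(P\otimes Q)=0\ \Longrightarrow\ \mu_{\max}(P)\leq-\mu(Q),\\
\mu_{\min}(P)>-\mu(Q)&\ \Longrightarrow\ H^1(P\otimes Q)=0\ \Longrightarrow\ \mu_{\min}(P)\geq-\mu(Q).
\end{aligned}
\end{equation}
The stable bundles of any given rational slope form one algebraic family, parametrized by $E$; see \cite{at} and \cite[Chapter~14]{pol}.

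The aim of this section is the following result.

\begin{proposition}\label{chain}
Let $c_1,\dots,c_{k-1}\in[1,r]$ be good. Put $\nu_1=n$ and $\nu_{l+1}=n-r/c_l$.
\begin{itemize}\itemsep=-2pt
\item[\rm(a)] If $c_l<\nu_l$ for all $l<k$ and $\nu_k>0$, then $h_k=g_k$.
\item[\rm(b)] Suppose that $c_l\geq\nu_l$ for all $l<k$, and that equality holds neither for $l=1$ nor for two consecutive values of $l$. If $\nu_k<0$, then $h_k=0$.
\end{itemize}
\end{proposition}

For each $c_l$ fix bundles $F$, $G$ as in (\ref{van}). That condition is open in $\Gamma$. So we can choose one set $\Gamma=\{(p_i,q_i):1\leq i\leq r\}$ which serves all the $c_l$, and for which the $2r$ points $p_i,q_i$ are distinct.

Let $L$ be a line bundle of degree $n$ on $E$ and let $V=H^0(L)^*$. For $p\in E$ let $e_p\in V$ be evaluation at $p$, which is defined up to a non-zero scalar. Our algebra is
$$
A=T(V)/(e_{p_1}e_{q_1},\dots,e_{p_r}e_{q_r}).
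$$
The dual space $A_l^*$ consists of the sections of $L^{\boxtimes l}$ on $E^l$ which vanish whenever two consecutive coordinates form a point of $\Gamma$.

Let $\pi_1,\pi_2:X\to E$ be the projections. For a bundle $P$ on $E$ put
\begin{equation}\label{phi}
\Phi(P)=\pi_{2*}(I_\Gamma\otimes\pi_1^*P)
=\ker\Bigl(H^0(P)\otimes\cO_E\to\bigoplus_{i=1}^rP|_{p_i}\otimes\cO_{q_i}\Bigr).
\end{equation}
Define bundles $P_1=L$ and $P_{l+1}=\Phi(P_l)\otimes L$.

\begin{lemma}\label{dual}
$H^0(P_l)=A_l^*$ for every $l\geq1$.
\end{lemma}

\begin{proof}
We show by induction that $P_l$ is a subsheaf of $A_{l-1}^*\otimes L$, equal to it away from the points $q_i$, with space of sections $A_l^*$. This is clear for $l=1$. If it holds for $l$, then $P_l|_{p_i}=A_{l-1}^*\otimes L|_{p_i}$. So by (\ref{phi}) the sections of $P_{l+1}$ are the elements of $A_l^*\otimes H^0(L)$ which vanish when the last two coordinates equal some $(p_i,q_i)$. These form $A_{l+1}^*$.
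\end{proof}

\begin{lemma}\label{step}
Let $F$, $G$ satisfy $(\ref{van})$, with $\mu(F)=c\geq1$. Then $N=R\pi_{1*}(I_\Gamma\otimes\pi_2^*G)$ is a semistable bundle of slope $-c$. Moreover, for any bundle $P$ on $E$ the following hold.
\begin{itemize}\itemsep=-2pt
\item[\rm(a)] If $\mu_{\min}(P)>c$, then the map in $(\ref{phi})$ is onto and $\mu_{\min}(\Phi(P))\geq-r/c$.
\item[\rm(b)] If $H^0(P\otimes N)=0$, and in particular if $\mu_{\max}(P)<c$, then $H^0(\Phi(P)\otimes G)=0$ and $\mu_{\max}(\Phi(P))\leq-r/c$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{van}), $H^*(F\otimes N)=0$. As $E$ is a curve, the same is true with $N$ replaced by either of its cohomology sheaves. The one in degree $1$ is torsion, because $H^1(G)=0$, and so it vanishes. The one in degree $0$ is a subsheaf of $H^0(G)\otimes\cO_E$, and it is semistable of slope $-c$ by (\ref{slopes}).

We have $H^0(\Phi(P)\otimes G)=H^0(I_\Gamma\otimes(P\boxtimes G))=H^0(P\otimes N)$. With (\ref{slopes}) this gives (b).

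In case (a), $\mu_{\min}(P)>1$. So $H^1(P)=0$ and $P$ is globally generated. Hence the map in (\ref{phi}) is onto and $\Phi(P)=R\pi_{2*}(I_\Gamma\otimes\pi_1^*P)$. Thus $H^1(\Phi(P)\otimes G)=H^1(P\otimes N)=0$, and (\ref{slopes}) applies again.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{chain}$]
(a) By Lemma~\ref{step}(a) and induction, $\mu_{\min}(P_l)\geq\nu_l>0$ for $l\leq k$, so that $\dim A_l=\deg P_l$. Surjectivity in (\ref{phi}) gives
$$
\rk P_{l+1}=\deg P_l,\qquad \deg P_{l+1}=n\deg P_l-r\rk P_l\qquad(l<k).
$$
Hence $\dim A_l=a_l>0$ for $l\leq k$, and $h_k=g_k$.

(b) We show that $\mu_{\max}(P_l)\leq\nu_l$ for all $l\leq k$ when $L$ is general. Then $A_k^*=H^0(P_k)=0$. If $c_l>\nu_l$, the step from $l$ to $l+1$ is Lemma~\ref{step}(b).

Suppose that $c_l=\nu_l$. Then $l\geq2$ and $\mu_{\max}(P_{l-1})<c_{l-1}$. By semicontinuity, (\ref{van}) for $c_{l-1}$ holds, with the same $F$, for all stable $G$ of slope $r/c_{l-1}$ outside a finite set $\Sigma$. This set does not depend on $L$. By Lemma~\ref{step}(b), every stable subsheaf of $P_l$ of slope $\nu_l$ is isomorphic to $L\otimes G^*$ for some $G\in\Sigma$.

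Let $N$ be the bundle attached to $c_l$ by Lemma~\ref{step}. Comparing determinants, we see that for all but finitely many $L$, no bundle $L\otimes G^*$ with $G\in\Sigma$ is a Jordan--H\"older factor of $N^*$. Since $\mu_{\max}(P_l)\leq c_l$, the image of a non-zero map $N^*\to P_l$ would be semistable of slope $c_l$, and so would contain one of these factors. Hence $H^0(P_l\otimes N)=0$, and Lemma~\ref{step}(b) completes the step.
\end{proof}

\section{Proof of Lemma~\ref{key}}

The idea is as follows. If $c$ is not good, then a general $I_\Gamma$ breaks canonically into pieces. These pieces can be deformed independently of each other, and this leaves very few possibilities for them.

We work in the bounded derived categories $D(E)$ and $D(X)$. Let $o$ be the origin of $E$. Let $\mathcal G$ be the group of autoequivalences of $D(E)$ generated by the shift, the tensor product with $\cO(o)$ and the Fourier--Mukai transform. We use the following standard facts \cite{mu1,pol}.

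The group $\mathcal G$ acts on the classes $(\rk,\deg)\in\Z^2$ through all of $SL_2(\Z)$. Its elements commute with $(-1)^*$, and they take the structure sheaf of a point to a shift of a stable bundle or of the structure sheaf of a point. For $\Psi_1,\Psi_2\in\mathcal G$, the exterior product of their kernels defines an autoequivalence $\Psi_1\boxtimes\Psi_2$ of $D(X)$, which takes $P\boxtimes Q$ to $\Psi_1P\boxtimes\Psi_2Q$. We call it a {\it product equivalence}. It commutes with $\iota^*$, where $\iota(p,q)=(p,-q)$.

For $Y\in D(X)$, the number $\chi(Y\otimes(P\boxtimes Q))$ depends only on the classes of $P,Q\in D(E)$. This defines an integral bilinear form $M_Y$ on $\Z^2\times\Z^2$. The rows of its matrix are, up to the order of the entries, the classes of
\begin{equation}\label{rows}
R\pi_{1*}Y\quad\text{and}\quad Y|_{E\times o}\quad\text{(derived restriction)}.
\end{equation}
So its entries are $\chi(Y)$, the rank of $Y$, and the degrees of $Y$ on $E\times o$ and on $o\times E$. If $Y$ is a sheaf and the last three vanish, then $Y$ has finite length $\chi(Y)$. In particular $M_Y\neq0$ for a non-zero sheaf. Product equivalences change $M_Y$ by substitutions from $SL_2(\Z)\times SL_2(\Z)$, and all such substitutions occur.

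Consider the abelian variety $S=X^r\times\Pic^0(X)$, of dimension $2r+2$. The symmetric group $\mathfrak S_r$ and the involution $\iota$ act on it by group automorphisms. By a {\it family} we mean an object $Y$ of the bounded derived category of $U\times X$, where $U\subset S$ is a dense invariant open set, whose derived fibres are non-zero and satisfy
$$
Y_{\sigma s}\cong Y_s\quad(\sigma\in\mathfrak S_r),\qquad Y_{\iota s}\cong\iota^*Y_s .
$$
We shrink $U$ whenever necessary. The integral functor with kernel $Y$ takes $\cO_s$ to $Y_s$, and so gives the Kodaira--Spencer map
$$
\ks_Y:T_sS=\Ext^1(\cO_s,\cO_s)\to\Ext^1(Y_s,Y_s).
$$
This map is natural in $Y$ and compatible with product equivalences. Call families $Y^1,\dots,Y^m$ a {\it complete system} if
$$
(\ks_{Y^j})_j:T_sS\to\bigoplus_j\Ext^1(Y^j_s,Y^j_s)
$$
is bijective for all $s\in U$.

For $s=(\Gamma,\beta)$ with distinct points put $I_s=I_\Gamma\otimes\beta$. The family $I$ is by itself a complete system, because $\operatorname{Hilb}^r(X)\times\Pic^0(X)$ is the moduli space of these rank one sheaves. A complete system stays complete if a product equivalence is applied to one of its members.

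The next statement is a form of Mukai's lemma \cite{mu2}.

\begin{lemma}\label{split}
A complete system stays complete if one of its members is replaced by the list of its non-zero cohomology sheaves.
\end{lemma}

\begin{proof}
Shrink $U$ so that the cohomology sheaves of the member $Y$ are flat over $U$. Truncation then commutes with taking fibres. It is enough to replace $Y$ by two complementary truncations $Y'$ and $Y''$. Fix $s$ and drop it from the notation. We have a triangle
$$
Y'\xrightarrow{\,i\,}Y\xrightarrow{\,p\,}Y''\to Y'[1]\qquad\text{with}\quad\Hom(Y',Y'')=0.
$$
Call $u\in\Ext^1(Y,Y)$ {\it compatible} with $(u',u'')\in\Ext^1(Y',Y')\oplus\Ext^1(Y'',Y'')$ if $ui=iu'$ and $pu=u''p$. Since $\Hom(Y',Y'')=0$, each $u$ is compatible with at most one pair. By naturality, $\ks_Y(v)$ is compatible with $(\ks_{Y'}(v),\ks_{Y''}(v))$. As $\ks_Y$ is onto, we obtain a linear map $u\mapsto(u',u'')$ defined on all of $\Ext^1(Y,Y)$. We must show that it is bijective.

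By Serre duality $\Ext^2(Y'',Y')=\Hom(Y',Y'')^*=0$. So any pair $(u',u'')$ commutes with the connecting map $Y''\to Y'[1]$, and extends to a morphism of triangles. This proves surjectivity.

Suppose that $ui=0$ and $pu=0$. Using $\Hom(Y',Y'')=0$ once more, we get $u=iwp$ with $w\in\Ext^1(Y'',Y')$. Every $z\in\Ext^1(Y,Y)$ is compatible with some pair, so $pzi=0$. Therefore $\operatorname{tr}(zu)=\pm\operatorname{tr}(pziw)=0$. The Serre pairing on $\Ext^1(Y,Y)$ is non-degenerate, so $u=0$.
\end{proof}

Suppose that a complete system consists of sheaves flat over $U$. Its classifying morphism, from $U$ to the $m$th power of the stack of coherent sheaves on $X$, has smooth source and is onto on tangent spaces. So it is smooth, and hence open. This gives the following property.
\begin{equation}\label{open}
\parbox{0.85\textwidth}{If $(Y^1_s,\dots,Y^m_s)$ is deformed over an irreducible base, then the general member of the deformation is isomorphic to $(Y^1_t,\dots,Y^m_t)$ for some $t\in U$.}
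\end{equation}

\begin{lemma}\label{rank}
If $Y^1,\dots,Y^m$ is a complete system of sheaves, then $\sum_j\rk M_{Y^j_s}\leq2$.
\end{lemma}

\begin{proof}
Take the determinants of the two objects (\ref{rows}) for each $Y^j_s$. This gives a morphism $\delta$ from $U$ to a component of $\Pic(E)^{2m}$. Being a rational map of abelian varieties, $\delta$ extends to $S$ and is a translate of a homomorphism. It is invariant under $\mathfrak S_r$. It is also invariant under $\iota$, since $\iota^*$ does not change the objects (\ref{rows}). So the homomorphism kills the subgroups $(\sigma-1)S$ and $(\iota-1)S$. The quotient of $S$ by their sum has dimension $2$: what survives is $\sum p_i$ and the first component of $\beta$. Thus $\dim\delta(S)\leq2$.

Now translate $Y^j_s$ by $(t_j,o)$ and tensor it with $\pi_1^*\beta_j$, where $t_j\in E$ and $\beta_j\in\Pic^0(E)\cong E$ are chosen independently for each $j$. If one of the objects (\ref{rows}) has rank $y$ and degree $x$, its determinant changes by $xt_j+y\beta_j$. So the determinants sweep out a variety of dimension $\sum_j\rk M_{Y^j_s}$. By (\ref{open}) this variety lies in $\delta(S)$.
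\end{proof}

\begin{proof}[Proof of Lemma~$\ref{key}$]
The numbers $1$ and $r$ are good, because $r$ general points impose independent conditions on the sections of a line bundle of degree $r$. Let $c\in(1,r)$ be a rational number which is not good. We shall find an exceptional interval containing it.

{\bf Step 1: two pieces.} For all stable $F$, $G$ of slopes $c$, $r/c$, the sheaf $I_s\otimes(F\boxtimes G)$ has non-zero $H^0$ and $H^1$. Choose a product equivalence $\Psi$ such that, for every $x\in X$, the object $\Psi^{-1}\cO_x$ is a shift of $F^*\boxtimes G^*$ for some such $F$, $G$. Then $\Ext^*(\cO_x,\Psi I_s)$ is non-zero in two degrees. Near a general $x$ the cohomology sheaves of $\Psi I_s$ are locally free, so two of them have positive rank. By Lemmas~\ref{split} and~\ref{rank} there are no others, and the form $M$ of each has rank one.

Applying $\Psi^{-1}$ to the truncation triangle, we get a complete system $B,C$ and a triangle
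\begin{equation}\label{tri}
B_s\to I_s\to C_s\to B_s[1].
\end{equation}
For $F$, $G$ corresponding to a general $x$, the cohomology of $B_s\otimes(F\boxtimes G)$ is non-zero and lies in degree $0$. That of $C_s\otimes(F\boxtimes G)$ is non-zero and lies in degree $1$. Write
$$
M_{B_s}=\ell\,f\otimes g,\qquad M_{C_s}=\ell'f'\otimes g',
$$
where $\ell,\ell'$ are positive integers and $f,g,f',g'$ are primitive linear forms on $\Z^2$.

{\bf Step 2: the structure of the pieces.} Choose a product equivalence $\Psi'$ such that the only non-zero entry of $M_{\Psi'B_s}$ is the Euler characteristic $\pm\ell$. Apply Lemmas~\ref{split} and~\ref{rank} to the complete system $\Psi'B,\Psi C$. They show that $\Psi'B_s$ has just one non-zero cohomology sheaf, which therefore has finite length $\ell$.

A sheaf of length $\ell$ on a smooth surface deforms, over an irreducible base, to the structure sheaf of $\ell$ distinct points. Indeed, the question is \'etale local, and on the affine plane it is the irreducibility of the variety of pairs of commuting matrices \cite{mt}. By (\ref{open}), our sheaf is of this kind for general $s$.

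Thus $\dim\Ext^1(B_s,B_s)=2\ell$, and $B_s$ is a direct sum of $\ell$ objects $P\boxtimes Q$. Here $P$ and $Q$ are shifts of stable bundles or of structure sheaves of points, with $\chi(P\otimes\,\cdot\,)=\pm f$ and $\chi(Q\otimes\,\cdot\,)=\pm g$. The same applies to $C_s$. Completeness now gives $\ell+\ell'=r+1$.

{\bf Step 3: arithmetic.} By (\ref{tri}), on classes $(y,x)$ and $(y',x')$ we have
\begin{equation}\label{form}
xx'-ryy'=\ell f(y,x)g(y',x')+\ell'f'(y,x)g'(y',x').
\end{equation}
Taking determinants,
$$
r=\ell\ell'\,|\det(f,f')|\,|\det(g,g')|\geq\ell\ell'\geq\ell+\ell'-1=r.
$$
So $\{\ell,\ell'\}=\{1,r\}$, and both $f,f'$ and $g,g'$ are bases of the dual of $\Z^2$.

{\bf Step 4: the interval.} Let $J$ be the largest interval in $(0,\infty)$ which contains $c$ and on which $f(1,t)f'(1,t)\neq0$. For $t\in J$, evaluate (\ref{form}) on $(1,t)$ and $(1,r/t)$. The left side is zero, so if one of $g(1,r/t)$, $g'(1,r/t)$ vanished then both would. This is impossible. Hence all four forms keep their signs along $J$.

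Let $t\in J$ be rational, and let $F$, $G$ be any stable bundles of slopes $t$, $r/t$. By (\ref{slopes}) and the K\"unneth formula, each summand $P\boxtimes Q$ of $B_s$ or $C_s$, tensored with $F\boxtimes G$, has non-zero cohomology in exactly one degree. This degree is the same as for $t=c$. So (\ref{tri}) gives $H^0(I_s\otimes(F\boxtimes G))\neq0$ for general $s$. By semicontinuity, $t$ is not good.

Consequently $J$ contains neither $1$ nor $r$. So $J\subset(1,r)$, and its endpoints are the zeros of $f(1,t)$ and $f'(1,t)$. As $f,f'$ is a basis, $J$ is a Farey interval. Suppose that $\ell'=r$, the other case being symmetric, and let $x/y$ be the endpoint with $f(y,x)=0$. Putting $(y',x')=(0,1)$ in (\ref{form}) shows that $r$ divides $x$. So $J$ is exceptional.
\end{proof}

\section{Sequences of good numbers}

\begin{lemma}\label{part}
For every $\delta>0$ there is a finite set $\Pi\subset[1,r]$ of good numbers, containing $1,2,\dots,r$, such that each interval between consecutive points of $\Pi$ is exceptional or has length less than $\delta$.
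\end{lemma}

\begin{proof}
Start with $\{1,2,\dots,r\}$. As long as there is a non-exceptional interval $(p/q,p'/q')$ of length at least $\delta$ between consecutive points, insert the mediant $(p+p')/(q+q')$. All intervals which arise are Farey intervals, and the process stops. Integers lie in no Farey interval. The only Farey intervals containing an inserted point are the interval it subdivides and the earlier intervals containing that one, and none of these is exceptional. So all our points are good by Lemma~\ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main2}$]
For an exceptional interval $(c,c')=(p/q,p'/q')$, one of the consecutive integers $pq'$, $p'q$ is divisible by $r$. Hence
\begin{equation}\label{ratio}
c'/c\leq r/(r-1).
\end{equation}
Choose $\Pi$ so that (\ref{ratio}) holds for all pairs of consecutive points.

We round the same sequence as in \cite{fib}. Put $\rho=\varphi_kn^2$, $\vartheta=\pi/(k+1)$ and $u_l=\sqrt\rho\,\sin((l+1)\vartheta)/\sin(l\vartheta)$. Then
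$$
u_{l+1}=n-\rho/u_l,\qquad r>n=u_1>\dots>u_{k-1}=\varphi_kn>1,\qquad u_k=0.
$$

If $r>\rho+1$, let $c_l$ be the least point of $\Pi$ greater than $u_l$, for $l<k$. By (\ref{ratio}), $r/c_l\geq(r-1)/u_l>\rho/u_l$. So $\nu_{l+1}<u_{l+1}$, and Proposition~\ref{chain}(b) gives $h_k=0=g_k$.

If $r\leq\rho-2$, let $c_l$ be the greatest point of $\Pi$ less than $u_l$. Since $r^2/(r-1)<r+2$, (\ref{ratio}) gives $r/c_l<\rho/u_l$. So $\nu_{l+1}>u_{l+1}$, and Proposition~\ref{chain}(a) applies.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{nil}$]
The lower bound is the Golod--Shafarevich theorem. If $\varphi_kn^2$ is not an integer, the upper bound follows from Theorem~\ref{main2}. Otherwise $\cos\frac{2\pi}{k+1}$ is rational, so $k\in\{2,3,5\}$. In these cases $\varphi_kn^2$ relations suffice: trivially for $k=2$, by \cite{ani} for $k=3$ and by \cite{five} for $k=5$.
\end{proof}

For Theorem~\ref{main1} we use a coordinate in which $c\mapsto n-r/c$ is a translation. Let
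$$
\alpha=\sqrt r\,e^{i\theta}=\frac n2+i\sqrt D,\qquad
\psi(c)=\frac{\arg(c-\bar\alpha)}\theta\in(0,\kappa)\quad\text{for real $c$}.
$$
The function $\psi$ is decreasing. Since $\alpha+\bar\alpha=n$ and $\alpha\bar\alpha=r$, we have $n-r/c-\bar\alpha=\alpha(c-\bar\alpha)/c$. Therefore $\psi(n-r/c)=\psi(c)+1$ for $c>0$, and
\begin{equation}\label{psi}
\psi(n)=1,\qquad\psi(r/n)=\kappa-2,\qquad\psi(0)=\kappa-1.
\end{equation}
Also, $\theta>\sin\theta=\sqrt{D/r}$ and $D\geq3/4$ give
\begin{equation}\label{kap}
\kappa<\pi\sqrt{r/D}\leq2n.
\end{equation}

Define the {\it width} of an interval $(c,c')$ to be $\psi(c)-\psi(c')$. Call the interval {\it wide} if $c$ is an integer with $c(n-c)=r-1$ and $c'=r/(n-c)$. There are at most two wide intervals, and there are none unless $r=\lfloor n^2/4\rfloor+1$. A wide interval has $n-r/c'=c$, so its width is $1$. Its right end $c'=c+1/(n-c)$ is not an integer, since $n-c=1$ would give $r=n$.

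\begin{lemma}\label{width}
An exceptional interval which is not wide has width at most $1/(\sqrt r-1)$. For every $\varepsilon>0$, any set of at most $3n$ such intervals has total width $O_\varepsilon(n^{-1+\varepsilon})$, uniformly in $r$.
\end{lemma}

\begin{proof}
Let the endpoints be $x/y$ and $x'/y'$, in either order, with $r\mid x$. In the ring $\Z[\alpha]$ put
$$
\eta=(x/r)\alpha-y,\qquad\xi=x'-y'\alpha,\qquad\zeta=\eta\xi=e+j\alpha\quad(e,j\in\Z).
$$
Then $x-y\bar\alpha=\bar\alpha\eta$, so
$$
(x-y\bar\alpha)(x'-y'\alpha)=\bar\alpha\zeta=e\bar\alpha+jr.
$$
The left side has imaginary part $(x'y-xy')\sqrt D=\pm\sqrt D$. So $e=\pm1$, and the angle $\gamma$ subtended by our interval at $\bar\alpha$ satisfies
$$
\sin\gamma=\frac{\sqrt D}{\sqrt r\,|\zeta|}=\frac{\sin\theta}{|\zeta|}.
$$
This angle is acute, since the interval has length at most $1$ and $\sqrt D>1/2$. As $|\zeta|\geq1$, concavity of the sine gives $\gamma\leq\theta/|\zeta|$. So the width is at most $1/|\zeta|$.

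If $j=0$, then $\xi$ is a unit, so $|\xi|=1$. This forces $y'=1$ and $x'(n-x')=r-1$. Also $\eta=\pm\bar\xi=\pm(\alpha-(n-x'))$, so $x/y=r/(n-x')$ and the interval is wide. Otherwise the width is at most $1/(|j|\sqrt r-1)$, which proves the first claim.

For the second claim, the intervals with $|j|>n$ contribute $O(1/n)$ in total. An interval is determined by $\zeta$ and its divisor $\xi$. In an imaginary quadratic field there are at most six units and at most $d(m)$ ideals of norm $m$, where $d$ is the divisor function. So $\zeta$ has at most $6d(|\zeta|^2)^2$ divisors. For $|j|\leq n$ this is $O_\varepsilon(n^{\varepsilon/2})$. Hence the remaining intervals contribute
$$
O_\varepsilon(n^{\varepsilon/2})\sum_{j=1}^n\frac1{j\sqrt r-1}=O_\varepsilon(n^{-1+\varepsilon}).
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main1}$]
Choose $\Pi$ as in Lemma~\ref{part}, so that its non-exceptional intervals have width at most $n^{-2}$. Let $W(m)$ be the largest total width of at most $m$ distinct intervals of $\Pi$. We claim that
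\begin{align}
k+W(k-1)<\kappa-1&\ \Longrightarrow\ h_k=g_k,\label{low}\\
k-W(k-1)>\kappa-1&\ \Longrightarrow\ h_k=0.\label{high}
\end{align}
In both cases we build the sequences $c_l$, $\nu_l$ of Proposition~\ref{chain} recursively. Note that $\psi(\nu_1)=1$ and $\psi(\nu_{l+1})=\psi(c_l)+1$.

For (\ref{low}), let $c_l$ be the greatest point of $\Pi$ less than $\nu_l$. Then $\psi(c_l)-\psi(\nu_l)$ is positive and at most the width of the interval with left end $c_l$. In particular the $c_l$ are distinct. By induction $\psi(\nu_l)\leq l+W(l-1)$. By (\ref{psi}) this gives $\nu_l>r/n>1$ for $l<k$, so that $c_l$ exists, and it gives $\nu_k>0$. Proposition~\ref{chain}(a) applies.

For (\ref{high}), let $c_l$ be the least point of $\Pi$ greater than $\nu_l$, with one exception: if $\nu_l$ is the left end of a wide interval, put $c_l=\nu_l$. In that case $l\geq2$, and $c_{l-1}$ is the right end of the same interval, which is not an integer. So the exception does not occur twice in a row.

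If $\nu_l<1$ for some $l<k$, then $c_l=1$ and $\nu_{l+1}=n-r<0$. By Proposition~\ref{chain}(b), $h_{l+1}=0$, and hence $h_k=0$. Otherwise $\psi(\nu_l)-\psi(c_l)$ is less than $1$ and at most the width of the interval with right end $c_l$. So the $c_l$ are again distinct, and $\psi(\nu_k)\geq k-W(k-1)>\kappa-1$. Thus $\nu_k<0$, and Proposition~\ref{chain}(b) applies. This proves the claim.

In case (i) there are no wide intervals, so $W(m)\leq m/(\sqrt r-1)$ by Lemma~\ref{width}. Substituting this, we find that the hypothesis of (\ref{low}) or of (\ref{high}) holds whenever
$$
|k+1-\kappa|>\frac{\kappa-2}{\sqrt r-2}.
$$
Since $D\geq10$, (\ref{kap}) gives $\kappa<\sqrt r$. So the right side is at most $\kappa/\sqrt r<\pi/\sqrt D$.

In cases (ii) and (iii), Lemma~\ref{width}, applied with $\varepsilon/2$, gives $W(3n)<\Delta$ for large $n$. So (\ref{low}) applies when $k+1\leq\kappa-\Delta$. The least $k$ with $k+1\geq\kappa+\Delta$ is at most $3n$ by (\ref{kap}), so (\ref{high}) applies to it. Then $h_k=0$ for all larger $k$ as well.

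The last assertion holds because $\Delta<1/2$ under its hypotheses.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{count}$]
We may assume that $n$ is large and that $r\geq\lfloor n^2/4\rfloor+2$. We count the pairs $(k,r)$ with $h_k\neq g_k$. By Theorem~\ref{main2}, at most $3\sqrt n$ of them have $k\leq\sqrt n$. For the others we use the classical count of lattice points near a convex curve.

Let $K<k\leq2K$, where $\sqrt n\leq K\leq2n$. Put $f(x)=n^2/(4\cos^2\frac\pi{x+1})$, so that $r=f(\kappa-1)$. For $x\asymp K$ we have $|f'(x)|\asymp n^2/K^3$ and $f''(x)\asymp\lambda$, where $\lambda=n^2/K^4$. By Theorem~\ref{main1}(ii) with $\varepsilon=0.1$, our pairs satisfy $|r-f(k)|\leq\delta$, where $\delta=O(n^{1.1}/K^3)$.

Three such points whose first coordinates lie in an interval of length $H$ span a triangle of area $O(H^3\lambda+H\delta)$. If $H$ is a small constant multiple of $\lambda^{-1/3}$, this area is less than $1/2$, so the points are collinear. A line contains $O(1+\sqrt{\delta/\lambda})$ of the points, since $f''\asymp\lambda$. So their number is
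$$
O\bigl(K\lambda^{1/3}(1+\sqrt{\delta/\lambda})\bigr)=O\bigl(n^{2/3}K^{-1/3}+n^{0.4}\bigr).
$$
Summing over $K=2^j\sqrt n$ gives $O(\sqrt n)$.
\end{proof}

\subsection{Some remarks}

{\bf 1.} \ Theorem~\ref{main1} gives exact Hilbert series at a bounded distance from $n^2/4$. Fix $j\geq2$ and let $r=\lfloor n^2/4\rfloor+j$. Then $D$ is $j$ or $j-\frac14$, according to the parity of $n$, and $\kappa=\pi n/(2\sqrt D)+O(1/n)$. Since $\pi/\sqrt D$ is irrational, $\kappa$ is equidistributed modulo $1$. So Conjecture~\ref{conj} holds for this $r$, in all degrees, for a set of $n$ of density one.

\medskip

\noindent{\bf 2.} \ The condition $\dim A_k=h_k$ is the non-vanishing of one of a set of minors, whose degrees in the coefficients of the relations are at most $n^k$. So the dimensions found above are also attained over every finite field which is large enough in terms of $n$ and $k$.

\medskip

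\noindent{\bf 3.} \ Exceptional intervals cannot be omitted from Lemma~\ref{key}. The definitions make sense for $r=2$, and then $c=3/2$ is not good. Indeed, a stable $F$ of slope $3/2$ has a non-zero section vanishing at $p_1$, a stable $G$ of slope $4/3$ has one vanishing at $q_2$, and their product vanishes on $\Gamma$. For this reason we expect that the remaining coefficient will require relations other than $e_pe_q$.

\begin{question}
Suppose that $|k+1-\kappa|<n^{-1+\varepsilon}$. Does the algebra of Section~$2$ have a deformation with $\dim A_k=g_k$?
\end{question}

\begin{thebibliography}{99}\itemsep=-2pt

\bibitem{ani} D.~Anick, Generic algebras and CW complexes, in {\it Algebraic topology and algebraic K-theory (Princeton, 1983)}, Ann. of Math. Stud. 113, Princeton Univ. Press, 1987.

\bibitem{at} M.~Atiyah, Vector bundles over an elliptic curve, Proc. London Math. Soc. 7 (1957), 414--452.

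\bibitem{cny} I.~Coskun, H.~Nuer and K.~Yoshioka, Weak Brill--Noether on abelian surfaces, arXiv:2408.06095.

\bibitem{como} M.~Coudron and R.~Movassagh, Unfrustration condition and degeneracy of qudits on trees, arXiv:1209.4395.

\bibitem{gosh} E.~Golod and I.~Shafarevich, On the class field tower, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 261--272.

\bibitem{hlsz} K.~He, Q.~Li, X.~Sun and J.~Zhang, Quantum Lov\'asz local lemma: Shearer's bound is tight, arXiv:1804.07055.

\bibitem{gs} N.~Iyudu and S.~Shkarin, The Golod--Shafarevich inequality for Hilbert series of quadratic algebras and the Anick conjecture, arXiv:1007.3944.

\bibitem{semi} N.~Iyudu and S.~Shkarin, Finite dimensional semigroup quadratic algebras with the minimal number of relations, arXiv:1104.2029.

\bibitem{five} N.~Iyudu and S.~Shkarin, Optimal 5-step nilpotent quadratic algebras, arXiv:1512.08594.

\bibitem{fib} N.~Iyudu and S.~Shkarin, Asymptotically optimal $k$-step nilpotency of quadratic algebras and the Fibonacci numbers, arXiv:1601.00554.

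\bibitem{two} N.~Iyudu and S.~Shkarin, Two problems from the Polishchuk and Positselski book on quadratic algebras, J. Noncommut. Geom. 12 (2018), 255--278.

\bibitem{mt} T.~Motzkin and O.~Taussky, Pairs of matrices with property L, II, Trans. Amer. Math. Soc. 80 (1955), 387--401.

\bibitem{mu1} S.~Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, Nagoya Math. J. 81 (1981), 153--175.

\bibitem{mu2} S.~Mukai, On the moduli space of bundles on K3 surfaces, I, in {\it Vector bundles on algebraic varieties (Bombay, 1984)}, Oxford Univ. Press, 1987.

\bibitem{pol} A.~Polishchuk, {\it Abelian varieties, theta functions and the Fourier transform}, Cambridge Univ. Press, 2003.

\bibitem{popo} A.~Polishchuk and L.~Positselski, {\it Quadratic algebras}, University Lecture Series 37, Amer. Math. Soc., 2005.

\bibitem{yy} S.~Yanagida and K.~Yoshioka, Semi-homogeneous sheaves, Fourier--Mukai transforms and moduli of stable sheaves on abelian surfaces, arXiv:0906.4603.

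\bibitem{yo} K.~Yoshioka, Fourier--Mukai transform on abelian surfaces, Math. Ann. 345 (2009), 493--524.

\end{thebibliography}

\end{document}
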